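# Critical points and non-smooth Siegel disk boundaries for the complexified Hénon map at arbitrary dissipation

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is proved that, for every Jacobian $0<|d|<1$, a Siegel disk of the complex Hénon map with winding number of bounded type has a critical point on its boundary. For these winding numbers, and for almost all others, the simple scaling that holds inside the disk is violated near the boundary by an explicit power, and the boundary is nowhere $C^1$-smooth. Non-smoothness was known for the golden mean and sufficiently small $|d|$. An arithmetic condition is necessary: for every $d$, a dense set of winding numbers gives disks with $C^\infty$ boundary.

The golden-mean Siegel disk of the complex logistic map $z\mapsto\lambda-z^2$ is known to be bounded by a fractal curve through the extremum $z=0$. Inside the disk, the distance between a point and its image after a Fibonacci number of steps shrinks by the factor $0.618$ from one Fibonacci number to the next. At the extremum the factor has the universal modulus $0.742$ [1, 2]. Graczyk and Świątek [3] showed that the presence of a critical point is a general fact. Any Siegel disk of bounded type that is compactly contained in the domain of a 1D analytic map has one on its boundary.

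It is natural to ask how much of this remains true for the invertible Hénon map
$$H(z,w)=(\lambda-z^2-dw,\ z),\qquad z,w,\lambda,d\in\mathbb C,\quad 0<|d|<1, \tag{1}$$
whose derivative never degenerates.

Isaeva and Kuznetsov [4] studied the golden-mean disk of (1) numerically at $d=-0.3$. They observed a fractal boundary and located a scaling center that plays the role of the extremum. The rigorous results obtained since then rest on the renormalization theory of [5] and require $|d|$ to be sufficiently small. In that regime Gaidashev, Radu and Yampolsky [6] proved that the golden-mean boundary is a topological circle, with a conditional extension to eventually periodic continued fractions. Yampolsky and Yang [7] proved that this circle is not $C^1$, and Yang [8] studied its finer geometry. By other methods, Lyubich and Peters [9] showed that for $|d|<1/4$ a dominated splitting on the whole Julia set excludes Siegel disks.

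In the present work we aim to establish critical behavior on the boundary of the disk for all $0<|d|<1$, without renormalization. Except in Theorem 3, $H$ may be any finite composition of maps $(z,w)\mapsto(p(z)-aw,z)$, $\deg p\ge2$, with total Jacobian $0<|d|<1$. Periodic disks are therefore covered as well. For such maps the points with bounded two-sided orbit form a compact set, and there are finitely many points of each period [10].

Let a fixed point have multipliers $\mu=e^{2\pi i\theta}$ and $\nu=d/\mu$, with $\theta$ irrational. The Schröder equation
$$H(h(\omega))=h(\mu\omega),\qquad h'(0)\ne0, \tag{2}$$
has a formal solution centered at this point. By Siegel's theorem [11], it converges if $\theta$ is Diophantine, that is, if for some $\gamma>0$ and $\tau\ge1$
$$\operatorname{dist}(k\theta,\mathbb Z)\ge\gamma k^{-\tau},\qquad k\ge1. \tag{3}$$
Numbers with $\tau=1$, such as the golden mean, are of *bounded type*. Almost every $\theta$ satisfies (3) for each $\tau>1$.

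By (2), the values of $h$ have bounded orbits. So $h$ is bounded and its radius of convergence is finite. We rescale $\omega$ so that **this radius equals 1**, and write $\mathbb D$ for the unit disk. The Siegel disk is $\Delta=h(\mathbb D)$, and its boundary is $\Gamma=\overline\Delta\setminus\Delta$. Throughout, $y=1-|\omega|$.

**Theorem 1.** *Let $\theta$ be of bounded type. For every $s\in(|d|,1)$ there are a point $x_c\in\Gamma$ and a unit vector $\xi$, which is a limit of tangent vectors to $\Delta$, such that*
$$|DH^k(x_c)\xi|\le s^k\quad\text{for all }k\in\mathbb Z. \tag{4}$$

For $s=\sqrt{|d|}$, (4) is the definition of a critical point of a diffeomorphism given by Crovisier and Pujals [12], following [13, 14]. It rules out a dominated splitting on $\Gamma$.

This point is the analog of the extremum. For the map (1) and $x_c=(z_c,w_c)$, the cases $k=\pm1$ give $|\xi_1|\le\sqrt{|d|}$ and $|\xi_1+2w_c\xi_2|\le\sqrt{|d|}$. Hence the $z$-coordinate $w_c$ of $H^{-1}(x_c)$ lies within $\sqrt{|d|/(1-|d|)}$ of $0$.

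**Theorem 2.** *Let (3) hold with $\tau<2$. If $a,b\ge0$ and*
$$C^{-1}y^{a}\le|h'(\omega)|\le Cy^{-b}\quad\text{in }\mathbb D, \tag{5}$$
*then $4a+6b\ge2-\tau$.*

**Corollary 1.** *If (3) holds with $\tau<2$, then $\Gamma$ is not a $C^1$ curve in a neighborhood of any of its points.*

Let $q_j$ be the denominators of the convergents of $\theta$. For bounded type, simple scaling means that $|H^{q_j}(x)-x|$ is of order $1/q_j$. It holds on each invariant curve in $\Delta$, but it fails by a definite power as the curves approach $\Gamma$.

**Corollary 2.** *If $\theta$ is of bounded type, there is no constant $C$ such that*
$$C^{-1}q_j^{-1/11}\le q_j\,|H^{q_j}(x)-x|\le Cq_j^{1/11}$$
*for all $j$ and all $x=h(\omega)$ with $1/2\le|\omega|<1$.*

**Theorem 3.** *Fix $0<|d|<1$. For a dense set of $\theta$, the map (1) with multiplier $e^{2\pi i\theta}$ at a fixed point has a Siegel disk for which $h$ extends to a $C^\infty$ embedding of $\overline{\mathbb D}$.*

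The method for Theorems 1 and 2 is the following.

1) From the tangent and stable directions along the disk we build a substitute for the Schwarzian derivative of $h$.

2) We show that if it grows slowly, then $h$ continues beyond $\mathbb D$, which is impossible.

3) In the absence of critical points we obtain slow growth from a bound on the area of $\Delta$.

The idea of combining the Schwarzian with area comes from [3]. In the plane a bounded disk has finite area automatically. In $\mathbb C^2$ it need not, and we use the volume of the basin instead. Theorem 3 carries the 1D construction of Avila, Buff and Chéritat [15, 16] over to Hénon maps.

For a function $f$ on $\mathbb D$ we write $f_k(\omega)=f(\mu^k\omega)$, and $\hat f(j)$ for its Taylor coefficients. Positive constants $c,C$ may change from line to line. Put
$$u=h',\qquad A=DH(h),\qquad A^{(k)}=DH^k(h).$$
Then $A^{\pm1}$ is bounded and $Au=\mu u_1$, so $|u_1|/|u|$ is bounded above and below. Cauchy's estimate gives $|u|\le C/y$.

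The first lemma is essentially classical [17]. We include the proof because its formulas are needed later.

**Lemma 1.** *There is an injective holomorphic map $\Phi:\mathbb D\times\mathbb C\to\mathbb C^2$ with Jacobian 1 such that $\Phi(\omega,0)=h(\omega)$ and $H\Phi(\omega,t)=\Phi(\mu\omega,\nu t)$. The vector $v=\partial_t\Phi(\cdot,0)$ satisfies $Av=\nu v_1$, $\det(u,v)=1$ and*
$$|v|\le C|u|\sum_{k\ge0}|\nu|^k|u_k|^{-2}. \tag{6}$$

*Proof.* The zero set of $u$ is discrete, invariant under the rotation, and omits $0$. So it is empty. If $h(\omega)=h(\omega')$, then $h(\zeta\omega)=h(\zeta\omega')$ for $\zeta=\mu^k$, hence for all $|\zeta|\le1$, and so $\omega=\omega'$.

Choose a holomorphic $v^0$ with $\det(u,v^0)=1$. Then $Av^0=\nu v^0_1+\varphi u_1$ for a scalar function $\varphi$. The vector $v=v^0+\psi u$ satisfies $Av=\nu v_1$ exactly when $\varphi+\mu\psi=\nu\psi_1$. The only solution bounded on each circle is
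$$\psi=-\mu^{-1}\sum_{k\ge0}(\nu/\mu)^k\varphi_k.$$
This defines a holomorphic $v$. By uniqueness, the same $v$ results from the non-holomorphic choice $v^0\perp u$. For that choice $|v^0|=1/|u|$ and $|\varphi|\le C|u|^{-2}$, which gives (6).

Expanding vectors in the basis $u_k,v_k$, we get
$$\|(A^{(k)})^{-1}\|\le|u||v_k|+|\nu|^{-k}|u_k||v|. \tag{7}$$
Put $R(\omega,\xi)=H(h+\xi)-H(h)-A\xi=O(|\xi|^2)$, and seek $\Phi=h+tv+U$ with $U=O(t^2)$. The conjugacy equation is equivalent to
$$U(\omega,t)=-\sum_{k\ge0}(A^{(k+1)})^{-1}R\bigl(\mu^k\omega,\ \nu^ktv_k+U(\mu^k\omega,\nu^kt)\bigr). \tag{8}$$
On $|\omega|<r<1$, the bound (7) is $O(|\nu|^{-k})$. So for $|t|<\varepsilon(r)$ the right side of (8) is a contraction of a ball in the norm $\sup|U|/|t|^2$. This defines $\Phi$ near $t=0$, and the formula $\Phi=H^{-k}\Phi(\mu^k\omega,\nu^kt)$ extends it to all $t$.

The Jacobian of $\Phi$ is invariant under $(\omega,t)\mapsto(\mu\omega,\nu t)$ and equals 1 at $t=0$. Hence it equals 1 everywhere. Finally, $\Phi$ is injective near each compact subset of $\mathbb D\times\{0\}$, and therefore everywhere by the conjugacy equation. ∎

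In particular $h$ is a homeomorphism onto $\Delta$, and $\Gamma$ is the set of limit values of $h$ as $y\to0$.

Let us now construct the Schwarzian. Since $\det(u,v)=1$, there are holomorphic functions $n,\kappa,\beta$ with
$$u'=nu+\kappa v,\qquad v'=\beta u-nv. \tag{9}$$
We put
$$S=n'-n^2/2.$$
In one dimension $n$ would be $h''/h'$, and $S$ would be the Schwarzian derivative of $h$. Consider also the trilinear form
$$T(\xi,\eta,\zeta)=\det\bigl(DH(x)^{-1}D^2H(x)(\xi,\eta),\ \zeta\bigr).$$
It is symmetric in $\xi,\eta$, and it is polynomial in $x$ because the Jacobian is constant. We evaluate it at $x=h(\omega)$, and write $\dot T$ for its $x$-derivative in the direction $u$.

**Lemma 2.** *With $P=T(u,u,v)$,*
$$\kappa=-\sum_{k\ge1}(\nu/\mu^2)^k\,T(u,u,u)_{-k},\qquad \beta=-\sum_{k\ge0}\nu^k\,T(u,v,v)_k, \tag{10}$$
$$\mu^2S_1-S=N:=\dot T(u,u,v)+2\kappa T(u,v,v)+\beta T(u,u,u)-P^2/2. \tag{11}$$

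*Proof.* Differentiate $Au=\mu u_1$ and $Av=\nu v_1$, and apply $A^{-1}$. With $Q=A^{-1}D^2H(h)$ this gives
$$Q(u,u)+nu+\kappa v=\mu n_1u+(\mu^2/\nu)\kappa_1v,$$
$$Q(u,v)+\beta u-nv=\nu\beta_1u-\mu n_1v.$$
Taking determinants with $v$ and $u$, we find
$$\mu n_1=n+P,\qquad (\mu^2/\nu)\kappa_1=\kappa-T(u,u,u),\qquad \nu\beta_1=\beta+T(u,v,v).$$
Iteration of the last two relations gives (10). The first gives $\mu^2S_1-S=P'-nP-P^2/2$. By (9),
$$P'=\dot T(u,u,v)+nP+2\kappa T(u,v,v)+\beta T(u,u,u),$$
and (11) follows. ∎

Along a radius $\omega=re^{i\alpha}$, (9) also gives
$$\bigl|\partial_r\log|u|-\operatorname{Re}(e^{i\alpha}n)\bigr|\le|\kappa||v|/|u|. \tag{12}$$

**Lemma 3.** *If $y^2S\to0$ and $y|\kappa||v|/|u|\to0$ uniformly as $y\to0$, then $yn\to0$ uniformly. If in addition $y^2S=O(y^\delta)$ with $0<\delta<1$, then $yn=O(y^\delta)$.*

*Proof.* On a radius put $t=-\log y$, $X=ye^{i\alpha}n$, $\sigma=y^2e^{2i\alpha}S$ and $Z=X/(2-X)$. Then
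$$\frac{dX}{dt}=-X+\frac{X^2}2+\sigma,\qquad \frac{dZ}{dt}=-Z+\frac\sigma2(1+Z)^2.$$
If $X\to2$ on some radius, then (12) gives $|u|=y^{-2+o(1)}$ there, contrary to $|u|\le C/y$. So on each radius $Z$ is bounded along some sequence of times tending to infinity. Since $\sigma\to0$, the equation for $Z$ then forces $|Z|<1$ at arbitrarily large times.

Choose $t_0$ such that $|\sigma|\le1/8$ for $t\ge t_0$. For $|Z|\le1$ we have $d|Z|/dt\le-|Z|+2|\sigma|$. So the inequality $|Z|<1$ persists once it holds at a time $t\ge t_0$. It is an open condition on $\alpha$, so by compactness it holds on all radii from a common time $t_1$ on. Hence
$$|Z(t)|\le e^{t_1-t}+2\int_{t_1}^te^{t'-t}|\sigma(t')|\,dt'.$$
Both assertions follow from $X=2Z/(1+Z)$. ∎

The next lemma passes from smoothness to analyticity. Statements of this kind are familiar for real invariant tori [18]. Here a direct argument with Taylor coefficients is available.

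**Lemma 4.** *If $\theta$ is Diophantine, the numbers $M(j)=|\hat h(j)|+|\hat u(j)|+|\hat v(j)|$ cannot decay faster than every power of $j$.*

*Proof.* Let $D=\deg H$. Define
$$B_p(j)=\sum M(j_1)\cdots M(j_p),$$
where the sum is over $j_1+\dots+j_p=j$ with all $0\le j_i\le j/2$. Since $\det(u,v)=1$, we have $M(0)\ge1$, so $B_p$ increases with $p$.

Fix $j\ge2$ and put $m=\lfloor j/2\rfloor$. Suppose that $\xi=O(\omega^{m+1})$ and $\rho\xi_1-A\xi=F$, where $\rho=1$ or $\rho=\nu$. Writing $\xi=fu+gv$, we get
$$\rho f_1-\mu f=\det(F,v_1),\qquad \rho g_1-\nu g=\det(u_1,F).$$
For $2\le l\le j$, the divisors $\rho\mu^l-\mu$ and $\rho\mu^l-\nu$ have modulus at least $cj^{-\tau}$. Therefore
$$|\hat\xi(j)|\le Cj^\tau\sum_{i+k+l=j,\ l>m}M(i)M(k)|\hat F(l)|. \tag{13}$$
In this sum $i,k\le j/2$. We apply (13) twice.

First write $h=h^-+\xi$, where $h^-$ is the Taylor polynomial of degree $m$, and take $\rho=1$. Then
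$$H(h^-)=h_1^-+\xi_1-A\xi+O(\omega^{2m+2}).$$
So for $m<l\le j$, $\hat F(l)$ is the $l$-th coefficient of $H(h^-)$. Thus
$$|\hat h(j)|\le Cj^\tau B_{D+2}(j). \tag{14}$$

Next write $v=v^-+\xi$ in the same way, and take $\rho=\nu$. For $l>m$, $\hat F(l)$ is the $l$-th coefficient of $DH(h)v^-$. In each resulting product at most one index exceeds $j/2$, and it belongs to a coefficient of $h$. Estimating that factor by (14), we obtain $|\hat v(j)|\le Cj^{2\tau}B_{2D+3}(j)$.

Since $\hat u(j)=(j+1)\hat h(j+1)$, we conclude, with $p=2D+3$, that
$$M(j)\le Cj^{2\tau}\bigl(B_p(j)+B_p(j+1)\bigr). \tag{15}$$
Only indices smaller than $j$ occur on the right.

Suppose now that $M(j)\le L(1+j)^{-K}$ for all $j$, with $K=2\tau+2$. We claim that for large $J$,
$$M(j)\le3L(1+j)^{-K}e^{-j/J}\quad\text{for all }j.$$
This is clear for $j\le J$. Let $j>J$ and use induction. In each product in (15) the two largest indices are at least $j/(2p)$, and the largest is determined by the others. Summing over the others gives
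$$M(j)\le C'j^{2\tau}\,j^{-K}\,j^{1-K}e^{-j/J}=C'j^{-K-1}e^{-j/J},$$
where $C'$ does not depend on $J$. This closes the induction if $J$ is large. But then the radius of convergence of $h$ exceeds 1, a contradiction. ∎

We shall use the Hölder–Zygmund classes $\Lambda^s$, $s\in\mathbb R$. A holomorphic $f$ belongs to $\Lambda^s$ if $f^{(m)}=O(y^{s-m})$ for one, equivalently every, integer $m\ge0$ with $m>s$. The norms are rotation invariant, and $f\in\Lambda^s$ if and only if $f'\in\Lambda^{s-1}$. Leibniz's rule gives $\Lambda^s\Lambda^t\subset\Lambda^t$ for $s>0$, $t\le s$, and $\Lambda^s\Lambda^t\subset\Lambda^{s+t}$ for $s,t<0$.

Under (3), equation (11) implies the following form of Rüssmann's estimate [19]:
$$N\in\Lambda^s\ \Longrightarrow\ S\in\Lambda^{s-\tau}. \tag{16}$$
Indeed, $\hat S(j)=\hat N(j)/(\mu^{j+2}-1)$. The points $k\theta$, $0\le k\le J$, are $\gamma J^{-\tau}$-separated modulo 1, so $\sum_{k=1}^J|\mu^k-1|^{-2}\le CJ^{2\tau}$. Parseval's identity for $N^{(m)}$ on the circle $y=1/(2J)$ gives $\sum_{J\le j<2J}|\hat N(j)|^2\le CJ^{-2s}$. Hence $\sum_{J\le j<2J}|\hat S(j)|\le CJ^{\tau-s}$, and summation over dyadic $J$ proves (16).

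*Proof of Theorem 2.* Suppose that $\delta=2-\tau-4a-6b>0$. Increasing $a$ and $b$ slightly, we may assume that they are positive, so that $\delta<1$. From (5), (6), (10) and (11) we get in turn
$$v=O(y^{-2a-b}),\quad \kappa=O(y^{-3b}),\quad \beta=O(y^{-4a-3b}),\quad N=O(y^{-4a-6b}).$$
By (16), $y^2S=O(y^\delta)$. Also $|\kappa||v|/|u|=O(y^{-3a-4b})$, and $3a+4b<1$. So Lemma 3 gives $n=O(y^{\delta-1})$.

Integration of (12) now shows that $\log|u|$ is bounded. Then $v,\kappa,\beta$ are bounded by (6) and (10), and (9) gives $u,v\in\Lambda^\delta$.

Assume that $u,v\in\Lambda^s$ with $s\ge\delta$. Then $h,\kappa,\beta,N\in\Lambda^s$, and so $S\in\Lambda^{s-\tau}\subset\Lambda^{s-2+\delta/2}$. Moreover $n=\det(u',v)\in\Lambda^{s-1}$.

If $s>1$, then $n^2\in\Lambda^{s-1}$. If $s\le1$, we use $n\in\Lambda^{s-1-\delta/4}$ to get $n^2\in\Lambda^{2s-2-\delta/2}$. In both cases
$$n'=S+n^2/2\in\Lambda^{s-2+\delta/2}.$$
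Thus $n\in\Lambda^{s-1+\delta/2}$, and (9) gives $u,v\in\Lambda^{s+\delta/2}$.

By induction $h,u,v$ belong to every $\Lambda^s$. This contradicts Lemma 4. ∎

For Theorem 1 we first show that tangent vectors to $\Delta$ undergo long periods of exponential contraction.

**Lemma 5.** *Let $\theta$ be of bounded type and $|d|<s^3<1$. There is no $c>0$ such that*
$$|u_k|\ge cs^k|u|\quad\text{in }\mathbb D\text{ for all }k\ge0. \tag{17}$$

*Proof.* Assume (17). Then (6), (10) and (11) give
$$|v|\le C/|u|,\qquad|\kappa|\le C|u|^3,\qquad|\beta|\le C/|u|,\qquad|N|\le C|u|^2. \tag{18}$$

1) *The disk has finite area.* Put $\rho=\min_{k\ge0}s^{-k}|u_k|$. This function is continuous, and it satisfies $c|u|\le\rho\le|u|$ and $\rho_1\ge s\rho$. Fix $r<1$. For $0\le\varepsilon\le1$ let
$$m(\varepsilon)=\max\bigl\{\rho^2\,|U/t^2|:\ |\omega|=r,\ |t|\le\varepsilon\rho(\omega)\bigr\},$$
with $U$ as in (8). The function $m$ is continuous.

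Suppose that $\varepsilon m(\varepsilon)\le1$ and $|t|\le\varepsilon\rho$. Then $|\nu^kt|/\rho_k\le\varepsilon$ for all $k\ge0$. So the vector argument of $R$ in the $k$-th term of (8) has norm at most $C|\nu^kt|/\rho_k$. By (7) and (18), that term is bounded by
$$C\Bigl(\frac{\rho}{\rho_k}+\frac{\rho_k}{|\nu|^k\rho}\Bigr)\frac{|\nu|^{2k}|t|^2}{\rho_k^2}\le C\frac{|t|^2}{\rho^2}\Bigl[\Bigl(\frac{|\nu|^2}{s^3}\Bigr)^k+\Bigl(\frac{|\nu|}{s}\Bigr)^k\Bigr].$$
Hence $m(\varepsilon)\le C_1$, where $C_1\ge1$ does not depend on $r$.

Put $\varepsilon_0=1/(2C_1)$. On $[0,\varepsilon_0]$ the continuous function $\varepsilon m(\varepsilon)$ starts at 0, and it is at most $1/2$ whenever it is at most 1. So it never exceeds $1/2$. It follows that $\Phi$ is bounded on the set $\{\omega\in\mathbb D,\ |t|\le\varepsilon_0\rho(\omega)\}$. Since $\Phi$ is injective and preserves volume, the volume $\pi\varepsilon_0^2\int_{\mathbb D}\rho^2$ of this set is finite. Therefore
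$$I(y):=\int_{1-2y<|\omega|<1}|u|^2\longrightarrow0\qquad(y\to0).$$
The mean value inequality now gives $y|u|\to0$ uniformly.

2) *We have $y^2S\to0$.* The function $F=\omega^2S$ satisfies $F_1-F=\omega^2N$ and has mean zero on circles. Let $E(y)$ be the maximum of $|F|$ on $|\omega|=1-y$, where $y\le1/4$.

Fix $\omega$ on this circle and a large $K$. As $\theta$ is of bounded type, the points $\mu^k\omega$, $0\le k\le K/y$, are $cy/K$-separated and $Cy/K$-dense in the circle. The disks of radius $y/2$ about them overlap at most $CK$ times. So the mean value inequality and (18) give, for these $k$,
$$|F_k-F|\le\sum_{0\le i\le K/y}|N_i|\le CK\,I(y)/y^2.$$
Between these points we use Cauchy's estimate $|F'|\le2E(y/2)/y$. We obtain
$$E(y)\le CK\,I(y)/y^2+(C/K)E(y/2),$$
with $C$ independent of $K$.

Choose $K$ with $C/K\le1/16$ and iterate this inequality. Since $N=O(y^{-2})$, (16) gives $E(y)=O(y^{-3})$, so the remainder $16^{-j}E(2^{-j}y)$ tends to 0. As $I$ is monotone, $y^2E(y)\le CKI(y)\sum_j4^{-j}\to0$.

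3) *Conclusion.* By (18), $y|\kappa||v|/|u|\le Cy|u|\to0$. Lemma 3 and (12) show that $y\,\partial_r\log|u|\to0$ uniformly. So (5) holds for all $a,b>0$, contrary to Theorem 2. ∎

*Proof of Theorem 1.* Let $Y$ be the closure of the set of pairs $(x,\xi)$, where $x\in\Delta$ and $\xi$ is a unit tangent vector to $\Delta$ at $x$. This compact set is invariant under the normalized tangent map.

By Lemma 5, there are arbitrarily long orbit segments in $Y$ on which the average of $\log|DH(x)\xi|$ is below a fixed negative number. Take a weak limit of their empirical measures, and then a suitable ergodic component. This gives an ergodic measure on $Y$ for which the average is some $\chi<0$.

The projection of this measure to $\overline\Delta$ has Lyapunov exponents $\chi$ and $\log|d|-\chi$. An ergodic measure of a smooth diffeomorphism whose exponents are all negative is carried by an attracting cycle [20, Supplement]. There is no such cycle in $\overline\Delta$, because it would attract an open part of $\Delta$, whereas all points of $\Delta$ are recurrent. Hence $\chi\le\log|d|$.

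Now fix $s\in(|d|,1)$. For a typical pair in $Y$ we have $s^{-k}|DH^k(x)\xi|\to0$ as $k\to+\infty$. So for every $L>1$ there are $\omega\in\mathbb D$ and $l>0$ such that the sequence $G(k)=s^{-k}|u(\mu^k\omega)|$ satisfies $G(l)<G(0)/L$.

Since $G(k)\to0$ as $k\to-\infty$, the maximum of $G$ on $(-\infty,l]$ is attained at some $k_0$. We have $G(k_0)>LG(l)$, and consecutive terms of $G$ have bounded ratio. So $l-k_0\ge c\log L$. Thus the unit tangent vector at $h(\mu^{k_0}\omega)$ satisfies (4) for all $k\le c\log L$.

Letting $L\to\infty$ along a subsequence, we get a pair $(x_c,\xi)\in Y$ satisfying (4) for all $k$. If $x_c$ were in $\Delta$, then $\xi$ would be tangent to $\Delta$, and its forward images could not tend to zero. So $x_c\in\Gamma$. ∎

*Proof of Corollary 1.* Suppose that $\Gamma$ is a $C^1$ curve near $x$. Choose linear coordinates $p_1,p_2$, neither of which vanishes on its tangent at $x$.

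Near $x$, the line $p_1=p_1(x)$ meets $\overline\Delta$ in a countable set. So there are arbitrarily small bidisks $W=W_1\times W_2$ about $x$ such that $\overline\Delta$ misses $\overline W_1\times\partial W_2$, and $\Gamma\cap W$ is a graph over a $C^1$ arc $\ell$ that cuts $W_1$ in two. Over each half, $\Delta\cap W$ is a branched covering of finite degree, possibly zero.

The number of points of $\Delta\cap W$ over a point of $\ell$, counted with multiplicity, is lower semicontinuous and bounded by these degrees. Take a point of $\ell$ where this number is maximal. Over nearby points of $\ell$, the points of $\Delta\cap W$ stay close to those over the chosen point, and so away from $\Gamma$. After moving $x$ and shrinking $W$, we may therefore assume that no point of $\Delta\cap W$ lies over $\ell$.

Now, as $p_1$ tends to a point of $\ell$, all sheets tend to the same point of $\Gamma$. If there were two or more sheets over one half, their discriminant would be a nonzero holomorphic function tending to zero along $\ell$. This is impossible. So each degree is at most 1, and at least one equals 1.

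On a half of degree 1, the inverse $\psi$ of $p_1\circ h$ is univalent, and $|\psi|\to1$ at $\ell$. Let $g$ map $\mathbb D$ conformally onto a subdomain of this half, bounded by a $C^1$ Jordan curve that follows $\ell$ near $p_1(x)$. By Lindelöf's theorem [21, Theorem 3.2], $\arg g'$ is continuous on $\overline{\mathbb D}$. Hence $(1-|\zeta|)\,g''(\zeta)/g'(\zeta)\to0$ as $|\zeta|\to1$, and
$$|g'(\zeta)|^{\pm1}=O\bigl((1-|\zeta|)^{-\varepsilon}\bigr)\quad\text{for every }\varepsilon>0.$$
By reflection, $\psi\circ g$ extends conformally across the corresponding arc of the unit circle. Therefore $|p_1(u)|^{\pm1}=O(y^{-\varepsilon})$ for all $\omega$ with $h(\omega)$ in some neighborhood of $x$.

Repeat the argument for $p_2$ inside this neighborhood. We get $|u|^{\pm1}=O(y^{-\varepsilon})$ in the part of $\mathbb D$ near some point of the unit circle. Finitely many images of this region under the rotation cover an annulus $r<|\omega|<1$. Since $Au=\mu u_1$, (5) then holds for all $a,b>0$, contrary to Theorem 2. ∎

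*Proof of Corollary 2.* Assume that the bounds hold, and put $\eta=1/11$. The angles $\operatorname{dist}(q_j\theta,\mathbb Z)$ are comparable to $1/q_j$ and have bounded consecutive ratios. So any small angle $\alpha>0$ is a sum of those not exceeding $\alpha$, each used a bounded number of times. The upper bound therefore gives
$$|h(e^{2\pi i\alpha}\omega)-h(\omega)|\le C\alpha^{1-\eta}.$$
By Cauchy's formula, $|u|\le Cy^{-\eta}$ and $|u'|\le Cy^{-1-\eta}$.

The lower bound and Taylor's formula along a circle now give
$$cq_j^{-1-\eta}\le|u|/q_j+y^{-1-\eta}/q_j^2.$$
Take the first $j$ with $cq_j^{1-\eta}\ge2y^{-1-\eta}$. Then $|u|\ge cq_j^{-\eta}/2\ge c'y^{\eta(1+\eta)/(1-\eta)}$. So (5) holds with $a=6/55$ and $b=1/11$. But $4a+6b=54/55<1$, contrary to Theorem 2. ∎

It remains to construct smooth boundaries.

*Proof of Theorem 3.* Let $H_\theta$ be the map (1) with
$$\lambda=z_0^2+(1+d)z_0,\qquad z_0=-(\mu+\nu)/2.$$
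Its fixed point $(z_0,z_0)$ has multipliers $\mu,\nu$, with eigenvectors $(\mu,1)$ and $(\nu,1)$. In this proof we normalize the solution $h_\theta$ of (2) by $h_\theta'(0)=(\mu,1)$, and denote its radius of convergence by $r(\theta)$. For rational $\theta$ put $r(\theta)=0$.

1) *Semicontinuity.* The functions $h_\theta$ are bounded uniformly in $\theta$. Let $\theta_j\to\theta$ and $r(\theta_j)\ge\rho>0$. Every limit of $h_{\theta_j}$ solves (2) for $H_\theta$ in $|\omega|<\rho$. Then $\theta$ is irrational, since $H_\theta$ has no curve of periodic points. By uniqueness of the formal solution, $r(\theta)\ge\rho$ and $h_{\theta_j}\to h_\theta$ locally uniformly in $|\omega|<\rho$. In particular $r$ is upper semicontinuous.

2) *If $0<\rho<r(\theta)$, there are $\theta'>\theta$ arbitrarily close to $\theta$ with $r(\theta')\ge\rho$.* Fix a large $K$ and an integer $k_0>6K$. For small $\delta$ there is $\theta'\in(\theta,\theta+\delta)$ satisfying (3) with $\tau=2$ and $\gamma=K\delta$. Indeed, the conditions with $k\le k_0$ hold on the whole interval. The others exclude a set of measure at most
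$$\sum_{k>k_0}3k\cdot2K\delta k^{-3}<\delta.$$

Conjugate $H_{\theta'}$ by the affine map that matches its fixed point and eigenvectors with those of $H_\theta$. Then pass to the coordinates $\Phi$ of Lemma 1 for $H_\theta$. On a fixed bidisk $|\omega|,|t|<\rho'$, where $\rho<\rho'<r(\theta)$, the result has the form $L+f$. Here $L=\operatorname{diag}(\mu',\nu')$ is the linear part of $H_{\theta'}$, $f$ vanishes to second order, and $\varepsilon=\sup|f|\le C\delta$.

We apply the Newton scheme from the standard proof of Siegel's theorem [11], keeping track of $\gamma$. For $i+j\ge2$, the divisors $\mu'^i\nu'^j-\mu'$ and $\mu'^i\nu'^j-\nu'$ have modulus at least $c\gamma(i+j)^{-2}$. So on a bidisk smaller by $\sigma$, the solution of $V\circ L-LV=f$ satisfies
$$|V|\le C\varepsilon/(\gamma\sigma^4),\qquad|DV|\le C\varepsilon/(\gamma\sigma^5).$$
When the last quantity is small, conjugation by $\mathrm{id}+V$ replaces $f$ by $f_+$, where
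$$f_++V\circ(L+f_+)-V\circ L=f\circ(\mathrm{id}+V)-f.$$
On a bidisk smaller by $4\sigma$, the new error therefore satisfies $\varepsilon_+/\gamma\le C\sigma^{-5}(\varepsilon/\gamma)^2$.

Use $\sigma=2^{-k}(\rho'-\rho)/8$ at step $k\ge0$. The scheme converges on the bidisk of radius $\rho$, provided that the initial $\varepsilon/\gamma$ is below a constant depending only on $d,\rho,\rho'$. Since $\varepsilon/\gamma\le C/K$, this holds for large $K$. Restricting the linearization to $t=0$ gives $r(\theta')\ge\rho$.

3) *One can arrange $r(\theta')=\rho$.* Take a rational $\theta''>\theta$ close to $\theta$. Let $\theta'$ be the largest point of $[\theta,\theta'']$ with $r(\theta')\ge\rho$, which exists by 1). Then $\theta'<\theta''$, and 2) excludes $r(\theta')>\rho$.

4) *Passage to the limit.* Start from any Diophantine $\theta_0$, and fix a strictly decreasing sequence $\rho_j\to\rho>0$ with $\rho_0=r(\theta_0)$. By 1) and 3), we can choose inductively points $\theta_j$ with $r(\theta_j)=\rho_j$, lying in the interiors of nested closed intervals $I_j$ of length at most $\varepsilon2^{-j}$, so that
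$$r<\rho_j+2^{-j}\ \text{ on }I_j,\qquad\|h_{\theta_{j+1}}-h_{\theta_j}\|_{C^{j+1}(|\omega|\le\rho)}<\varepsilon2^{-j}.$$
The limit $\theta$ has $r(\theta)=\rho$, and $h_\theta$ is $C^\infty$ on $|\omega|\le\rho$. For small $\varepsilon$ it is $C^1$-close to the embedding $h_{\theta_0}$, so it is an embedding. Since $|\theta-\theta_0|\le\varepsilon$, such $\theta$ are dense. ∎

As a result, the golden-mean disk at $d=-0.3$ computed in [4] has a critical point on its boundary, violates simple scaling by a definite power, and has a nowhere smooth boundary. The same holds at every level of dissipation. We have not proved that $\Gamma$ is a Jordan curve for all $|d|<1$, that the scaling factor keeps its 1D value, or that $x_c$ lies on the orbit of the scaling center found in [4].

**References**

[1] N.S. Manton, M. Nauenberg. Universal scaling behaviour for iterated maps in the complex plane. // Commun. Math. Phys., V. 89, 1983, P. 555–570.

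[2] M. Widom. Renormalization group analysis of quasi-periodicity in analytic maps. // Commun. Math. Phys., V. 92, 1983, P. 121–136.

[3] J. Graczyk, G. Świątek. Siegel disks with critical points in their boundaries. // Duke Math. J., V. 119, 2003, P. 189–196.

[4] O.B. Isaeva, S.P. Kuznetsov. Siegel disk for complexified Hénon map. // arXiv:0804.4238.

[5] D. Gaidashev, M. Yampolsky. Golden mean Siegel disk universality and renormalization. // arXiv:1604.00717.

[6] D. Gaidashev, R. Radu, M. Yampolsky. Renormalization and Siegel disks for complex Hénon maps. // J. Eur. Math. Soc., V. 23, 2021, P. 1053–1073.

[7] M. Yampolsky, J. Yang. The boundaries of golden-mean Siegel disks in the complex quadratic Hénon family are not smooth. // arXiv:1609.02600.

[8] J. Yang. Renormalization in the golden-mean semi-Siegel Hénon family: universality and non-rigidity; non-quasisymmetry. // arXiv:1707.04997; arXiv:1905.03357.

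[9] M. Lyubich, H. Peters. Structure of partially hyperbolic Hénon maps. // arXiv:1712.05823.

[10] S. Friedland, J. Milnor. Dynamical properties of plane polynomial automorphisms. // Ergodic Theory Dynam. Systems, V. 9, 1989, P. 67–99.

[11] V.I. Arnold. Geometrical methods in the theory of ordinary differential equations. Springer. 1988.

[12] S. Crovisier, E. Pujals. Critical set for surface diffeomorphisms revisited. // arXiv:2601.08208.

[13] E. Pujals, F. Rodriguez Hertz. Critical points for surface diffeomorphisms. // J. Mod. Dyn., V. 1, 2007, P. 615–648.

[14] F. Valenzuela. On critical point for two dimensional holomorphics systems. // arXiv:1105.0605.

[15] A. Avila, X. Buff, A. Chéritat. Siegel disks with smooth boundaries. // Acta Math., V. 193, 2004, P. 1–30; Smooth Siegel disks everywhere. // arXiv:1911.10056.

[16] A. Avila. Smooth Siegel disks via semicontinuity: a remark on a proof of Buff and Chéritat. // arXiv:math/0305272.

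[17] E. Bedford, J. Smillie. Polynomial diffeomorphisms of $\mathbb C^2$. II. Stable manifolds and recurrence. // J. Amer. Math. Soc., V. 4, 1991, P. 657–679.

[18] R. Calleja, A. Celletti, R. de la Llave. A KAM theory for conformally symplectic systems: efficient algorithms and their validation. // J. Differential Equations, V. 255, 2013, P. 978–1049.

[19] H. Rüssmann. On optimal estimates for the solutions of linear partial differential equations of first order with constant coefficients on the torus. // Lecture Notes in Phys., V. 38, 1975, P. 598–624.

[20] A. Katok, B. Hasselblatt. Introduction to the modern theory of dynamical systems (with a supplement by A. Katok and L. Mendoza). Cambridge Univ. Press. 1995.

[21] Ch. Pommerenke. Boundary behaviour of conformal maps. Springer. 1992.
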